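\documentclass[11pt]{article}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{itheorem}[theorem]{Informal Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{openquestion}[theorem]{Open Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\calZ}{\mathcal{Z}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\Bignorm}[1]{\Big\lVert #1\Big\rVert}
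\newcommand{\iprod}[1]{\langle #1\rangle}

\title{On Learning Mixtures of Gaussians at the Optimal Separation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how far apart the means of a mixture of $k$ spherical Gaussians in $\R^d$ must be for its parameters to be learnable in polynomial time. Regev and Vijayaraghavan [FOCS 2017] showed that a large constant times $\sqrt{\log k}$ is enough for polynomially many \emph{samples}. The efficient algorithms found since then assume equal variances, and need either a separation at least this large or a dimension below $\log k$. We prove the following.
\begin{itemize}
\item For unit variances, the threshold in every dimension is $\Delta^*=\min\{d,\log k\}/\sqrt{\log k}$. For \emph{every} $c>0$, a uniform mixture with separation $c\Delta^*$ can be learned to accuracy $\delta$ in time $\poly(k,d,1/\delta)\cdot k^{O(1/c^2)}$. Separation $o(\Delta^*)$ requires $k^{\omega(1)}$ samples.
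\item For unit variances and arbitrary means, the running time is polynomial in a condition number of the instance. This number is a lower bound on the samples needed to learn the weights even when the means are known.
\item For unknown and unequal variances $\sigma_j^2$ and weights at least $w$, separation $C\sqrt{\log(1/w)}\,(\sigma_i+\sigma_j)$ suffices for time $\poly(d,1/w,1/\delta)$. Neither the separation nor the time depends on the range of the means or of the variances.
\end{itemize}
The algorithms start from a polynomial-time procedure that, for any spherical mixture, outputs a short list with a point within $O(\sigma_j\sqrt{\log(1/w)})$ of each mean $\mu_j$.
\end{abstract}

\section{Introduction}

A spherical Gaussian mixture is a distribution of the form
\[
\calG=\sum_{j=1}^k w_j\,N(\mu_j,\sigma_j^2I_d).
\]
Given independent samples from $\calG$, we would like to estimate the weights $w_j$, means $\mu_j$ and standard deviations $\sigma_j$ to accuracy $\delta$. This is impossible with polynomially many samples unless the components are kept apart. Since the work of Dasgupta~\cite{Das99}, the usual assumption has been a lower bound on the distances between the means.

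Take for now equal weights and unit variances. Regev and Vijayaraghavan~\cite{RV17} proved that separation $C\sqrt{\log k}$, for a large constant $C$, allows learning from $\poly(k,d,1/\delta)$ samples, and that $o(\sqrt{\log k})$ does not when $d$ is of order $\log k$. Their algorithm takes exponential time, and they asked for an efficient one. After a sequence of advances~\cite{HL18,KSS18,DKS18,LL22,DK24,DD26}, that separation is within reach of polynomial time (see Section~\ref{sec:prior}).

These algorithms work by deciding which samples come from the same component. This cannot be done reliably when the separation is a small constant times $\sqrt{\log k}$, yet the lower bound of~\cite{RV17} does not rule out learning there. In dimensions below $\log k$ the threshold is smaller, and it was known only up to an unbounded factor~\cite{QGRDZ22}. Finally, the efficient algorithms that come close to $\sqrt{\log k}$ all use that the variances are equal, whereas the sample bound of~\cite{RV17} does not.

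\begin{question}
For given $k$ and $d$, what is the smallest separation at which a mixture of $k$ spherical Gaussians in $\R^d$ can be learned in polynomial time? Is it ever larger than the separation needed for polynomially many samples?
\end{question}

\subsection{Our Results}

We answer this question for unit variances in all dimensions. The answer is
\[
\Delta^*=\Delta^*(k,d)=\frac{\min\{d,\log k\}}{\sqrt{\log k}} .
\]
We state the results here for uniform weights. The formal versions of the upper bounds allow arbitrary unknown weights.

\begin{itheorem}[Upper bound in every dimension]\label{ithm:upper}
A uniform mixture of $k$ unit-variance Gaussians in $\R^d$ with separation $\Delta>0$ can be learned to accuracy $\delta$ in time
\[
\poly(k,d,1/\delta)\cdot\exp\Big(O\Big(\frac{\min\{d,\log k\}^2}{\Delta^2}\Big)\Big).
\]
For $\Delta=c\Delta^*$ this is $\poly(k,d,1/\delta)\cdot k^{O(1/c^2)}$, which is polynomial for every constant $c>0$.
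\end{itheorem}

See Theorem~\ref{thm:upper}. For small $c$ and $d\gg\log k$, we know of no earlier proof that even polynomially many samples suffice. For $d\ll\log k$, the theorem removes the factor $\sqrt{\log(\log k/d)}$ from the bound of~\cite{QGRDZ22}. The lower bounds of~\cite{RV17,QGRDZ22} match it in most dimensions, and we give a short proof that covers all of them (Theorem~\ref{thm:lower}).

\begin{itheorem}[Lower bound in every dimension]
For every $d=d(k)$, learning uniform mixtures of unit-variance Gaussians with separation $o(\Delta^*)$ requires $k^{\omega(1)}$ samples.
\end{itheorem}

The algorithm behind Informal Theorem~\ref{ithm:upper} does not use the separation directly. It uses only that the components are robustly linearly independent, as measured by
\[
\kappa=\max_{a\in\R^k\setminus\{0\}}\ \frac{\norm{a}_1}{\norm{\sum_j a_jN(\mu_j,I)}_1}.
\]

\begin{itheorem}[Bound for individual instances]
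A uniform mixture of unit-variance Gaussians can be learned in time $\poly(k,d,1/\delta,\kappa)$. Conversely, if the means are revealed but the weights are not, then $\Omega(\kappa)$ samples are needed to learn the weights to accuracy $1/\poly(k)$.
\end{itheorem}

See Theorem~\ref{thm:instance}. So when the weights are unknown, no configuration of means has a super-polynomial gap between time and samples.

Our last result concerns the general model of~\cite{RV17}.

\begin{itheorem}[Unequal variances]
There is a constant $C$ such that a uniform mixture of spherical Gaussians with unknown variances and $\norm{\mu_i-\mu_j}\ge C\sqrt{\log k}\,(\sigma_i+\sigma_j)$ for all $i\ne j$ can be learned to accuracy $\delta$ in time $\poly(k,d,1/\delta)$.
\end{itheorem}

See Theorem~\ref{thm:unequal}. It makes Theorem~5.1 of~\cite{RV17} efficient. It also drops three requirements of that theorem: known weights and variances, bounded parameters, and a separation that grows with the ratio $\rho_\sigma=\max_j\sigma_j/\min_j\sigma_j$.

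\paragraph{Coarse estimates.} All our algorithms begin with the following step (Theorem~\ref{thm:cover}).

\begin{itheorem}[Coarse estimates without separation]
For any uniform mixture of spherical Gaussians, one can find in time $\poly(k,d)$ a list of $\poly(k)$ points that contains, for every $j$, a point within $O(\sigma_j\sqrt{\log k})$ of $\mu_j$.
\end{itheorem}

The exponents of our polynomials are large, and we have not tried to reduce them. One natural statement remains out of our reach, namely the common generalization of Theorems~\ref{thm:upper} and~\ref{thm:unequal}.

\begin{openquestion}
With unknown and unequal variances, does separation $c\Delta^*(\sigma_i+\sigma_j)$ suffice for every constant $c>0$?
\end{openquestion}

\subsection{Prior Work and Comparison of Results}\label{sec:prior}

\paragraph{Unit variances in high dimension.} Vempala and Wang~\cite{VW04} handle separation about $\min\{k,d\}^{1/4}$. The algorithms of~\cite{HL18,KSS18,DKS18} handle $k^{\eps}$ in polynomial time and $C\sqrt{\log k}$ in quasi-polynomial time. Liu and Li~\cite{LL22} reach $(\log k)^{1/2+\eps}$ in polynomial time by representing moment tensors of high order implicitly. Diakonikolas and Kane~\cite{DK24} sharpen this to $C\sqrt{\log (k/\delta)}$ when all pairwise distances are comparable.

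\paragraph{Density estimation.} The closest work is the recent paper of Do and Dao~\cite{DD26}. They give a polynomial-time improper density estimator for all mixtures with a common spherical covariance, improving on~\cite{DK20,DK24}. Along the way they find a point within $O(\sqrt{\log(dk/w_j)})$ of each mean, which is essentially the equal-variance case of Theorem~\ref{thm:cover}. Followed by dimension reduction and local refinement, this should answer the question of~\cite{RV17} for unit variances and a large constant $C$, and we do not count that case as new. What we add is parameter recovery at all smaller separations, and unequal variances.

\paragraph{Low dimensions.} For $d=O(\log k/\log\log k)$, Qiao, Guruganesh, Rawat, Dubey and Zaheer~\cite{QGRDZ22} give a $\poly(k)$-time algorithm at separation $\Omega\big(\Delta^*\sqrt{\log(\log k/d)}\big)$, and a lower bound at separation $o(\Delta^*)$. For $d=1$, separation $\Delta^*$ is handled by the super-resolution results of Moitra~\cite{Moi15}. Our lower bound is the Borsuk--Ulam argument of~\cite{QGRDZ22}, which goes back to~\cite{HP15}, with parameters chosen to cover every $d$.

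\paragraph{Unequal variances.} The best previous algorithms that we know of take polynomial time at separation $k^\eps(\sigma_i+\sigma_j)$, and quasi-polynomial time near $\sqrt{\log k}\,(\sigma_i+\sigma_j)$~\cite{DKS18}. Kwon and Caramanis~\cite{KC20} show that the EM algorithm converges from a good starting point at separation of order $\sqrt{\log(k\rho_\sigma)}\,(\sigma_i+\sigma_j)$. They do not find the starting point efficiently.

\paragraph{Ideas taken from earlier work.} Building a low-dimensional space of tensors one factor at a time comes from~\cite{LL22,DK24}, and from tensor trains~\cite{Ose11}. We take one coordinate at a time where they take one degree at a time. Measuring $\norm{\mu}^{2n}$ through the span of the tensors $\mu_j^{\otimes n}$ is also an idea of~\cite{LL22}. Improving coarse centers by repeated denoising appears in~\cite{GKL25}. Splitting a sample into independent views, one of which selects a cell, is used in~\cite{DD26}. So is analytic continuation in the scale of the means, which underlies our Lemma~\ref{lem:noise}. The simultaneous diagonalization in Section~\ref{sec:equal} is standard (see~\cite{HK13}). The iteration in Section~\ref{sec:unequal} is a first-order relative of the one in~\cite{RV17}.

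\subsection{Overview of Techniques}

\paragraph{Local mixtures.} Suppose that every component has polynomially bounded density with respect to one standard Gaussian. Each of these densities is a product over the coordinates. We pass through the coordinates in order and maintain a small space of functions that nearly contains all the partial products. The space is pruned using a positive semidefinite matrix that dominates the contribution of each component. This matrix need not have low rank, and that is why unequal variances can be handled.

\paragraph{Doubling the dimension.} To reduce to local mixtures we need to know the means roughly. Split $\R^d$ into random blocks of coordinates. Given the component, the blocks are independent whatever its variance, and each block sees the same distances up to scale. Coarse estimates on one block let us keep only the samples from a group of nearby components of nearly equal variance. On a second block this group is a local mixture, so we can compute posterior means. These give coarse estimates on a third block of twice the dimension. After $O(\log d)$ rounds we reach the whole space.

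\paragraph{Small separation.} The local function spaces together give a vector of features whose expectations under the $k$ components are well conditioned whenever $\kappa$ is moderate. A spectral algorithm then recovers the parameters without ever clustering. To bound $\kappa$, we isolate one mean with a radial function of bandwidth $O(\min\{d,\log k\}/\Delta)$. Such a function is expensive to estimate on all of $\R^d$, but on $k$ given points it has an estimator whose variance does not grow with the dimension.

\section{Preliminaries}

Throughout, $\calG=\sum_{j=1}^kw_jN(\mu_j,\sigma_j^2I_d)$ with $k\ge2$. The algorithms are given $k$ and a number $w\le\min_jw_j$. Thus $k\le 1/w$. We write $\ell=\log(1/w)\ge\log 2$, with natural logarithms. The hidden index of the component that produced a sample is $J$. A mixture is \emph{standard} if every $\sigma_j=1$, and \emph{$\Delta$-separated} if $\norm{\mu_i-\mu_j}\ge\Delta$ for all $i\ne j$.

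\begin{definition}[Learning]
An algorithm \emph{learns $\calG$ to accuracy $\delta\in(0,1)$} if, with probability at least $0.9$, it outputs $k$ triples that after reordering satisfy $|\hat w_j-w_j|\le\delta w_j$, $\norm{\hat\mu_j-\mu_j}\le\delta\sigma_j$ and $|\hat\sigma_j-\sigma_j|\le\delta\sigma_j$ for all $j$.
\end{definition}

\begin{definition}[Covers]
Write $x^A$ for the orthogonal projection of $x$ onto a subspace $A$. A finite set $\calZ\subset A$ is an \emph{$r$-cover on $A$} if for every $j$ some $z\in\calZ$ has $\norm{z-\mu_j^A}\le r\sigma_j$. When $A=\R^d$ we just say $r$-cover.
\end{definition}

\begin{definition}[Condition number]
For distinct means and $K\ge1$, let
\[
\kappa_K=\max_{a\ne0}\ \norm{a}_1\Big/\Bignorm{\sum_ja_jN(\mu_j,KI)}_1,\qquad \kappa=\kappa_1 ,
\]
where the norm of a signed measure is the $L^1$ norm of its density.
\end{definition}

\paragraph{Conventions.} We count operations on real numbers, including elementary functions and Gaussian random draws, and we allow eigendecompositions in polynomial time. Running time includes drawing the samples. A procedure that exceeds its time bound is stopped and returns an arbitrary answer. We write $\gamma_n=N(0,I_n)$, and $G,G',G_0,G_1,\dots$ for independent standard Gaussian vectors. Matrix norms are operator norms unless stated otherwise. Appendix~\ref{app} lists the standard facts that we use.

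\begin{lemma}[Views]\label{lem:views}
Without knowing $\mu$, one can turn $X\sim N(\mu,\sigma^2I)$ with known $\sigma$ into $q$ independent \emph{views} $X_1,\dots,X_q\sim N(\mu,q\sigma^2I)$.
\end{lemma}
\begin{proof}
Let $X_i=X+\sigma\sqrt q\,(G_i-\frac1q\sum_{i'}G_{i'})$. These are jointly Gaussian, each has covariance $q\sigma^2I$, and their cross-covariances vanish.
\end{proof}

\begin{lemma}[Nearest point]\label{lem:nearest}
Let $|\calZ|\le e^L$, and suppose that some $z^*\in\calZ$ has $\norm{z^*-\mu}\le\sigma\sqrt L$. For $x\sim N(\mu,\sigma^2I)$, the point $z(x)\in\calZ$ nearest to $x$ satisfies $\norm{z(x)-\mu}\le5\sigma\sqrt L$ with probability at least $1-e^{-L}$.
\end{lemma}
\begin{proof}
Except with probability $e^Le^{-2L}$, every $z\in\calZ$ has $\iprod{x-\mu,z-z^*}\le2\sigma\sqrt L\norm{z-z^*}$. For $z=z(x)$ we have $\norm{z-\mu}^2\le\norm{z^*-\mu}^2+2\iprod{x-\mu,z-z^*}$. So $r=\norm{z-\mu}/(\sigma\sqrt L)$ satisfies $r^2\le1+4(r+1)$, and $r\le5$.
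\end{proof}

\section{Lower Bounds with \texorpdfstring{$O(\Delta^*)$}{O(Delta*)} Separation}

\begin{theorem}\label{thm:lower}
For every $C\ge1$ there is $c>0$ such that the following holds for all large enough $k$ and all $d\ge1$. There are two uniform, standard, $c\Delta^*$-separated mixtures $\calG,\calG'$ of $k$ Gaussians in $\R^d$ such that some mean of $\calG$ is at distance at least $c\Delta^*$ from every mean of $\calG'$, and $\norm{\calG-\calG'}_1\le k^{-C}$.
\end{theorem}

Learning such mixtures to accuracy $c\Delta^*/3$ therefore takes $\Omega(k^C)$ samples. The theorem is a special case of the following.

\begin{proposition}\label{prop:lower}
Let $1\le m\le d$ and $t\ge m$ be integers with $(2et/m)^m\le k$, and let $0<\Delta\le m/(34\sqrt t)$. Then there are two mixtures as in Theorem~\ref{thm:lower}, with $\Delta$ in place of $c\Delta^*$ and $\norm{\calG-\calG'}_1\le2^{1-t/2}$.
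\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Take $t=\lceil4C\log k\rceil\le5C\log k$, so that $2^{1-t/2}\le k^{-C}$ for large $k$. Fix $\eps\in(0,1)$ with $\eps\log(10eC/\eps)\le1$, and let $m=\min\{d,\lfloor\eps\log k\rfloor\}$. The function $(2et/x)^x$ increases on $(0,2t]$, so $(2et/m)^m\le(10eC/\eps)^{\eps\log k}\le k$. Since $m\ge\frac\eps2\min\{d,\log k\}$, Proposition~\ref{prop:lower} applies with $\Delta=c\Delta^*$ and $c=\eps/(68\sqrt{5C})$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
Let $N=\binom{m+t}{m}\le(2et/m)^m$. By comparing volumes, the ball of radius $4e\Delta t/m$ in $\R^m\subset\R^d$ contains $N$ points $y_1,\dots,y_N$ at mutual distance at least $2\Delta$. Fix a unit vector $u\in\R^m$. For $s$ on the boundary of the cube $[-1,1]^N$, let $y_i^\pm=y_i\pm s_i\Delta u/2$.

Map $s$ to the vector of differences $\sum_iP(y_i^+)-\sum_iP(y_i^-)$, where $P$ ranges over the $N-1$ monomials on $\R^m$ of degree $1$ to $t$. This map is odd and continuous, so it has a zero $s$ by the Borsuk--Ulam theorem. Both sets $\{y_i^+\}$ and $\{y_i^-\}$ are $\Delta$-separated. If $|s_i|=1$, then $y_i^+$ is at distance at least $\Delta$ from every point of $\{y_i^-\}$. Add the same $k-N$ distant, separated points to both sets to get the means of $\calG$ and $\calG'$.

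In $L^2(\gamma_d)$, the degree-$n$ Hermite part of the density of $N(y,I)$ with respect to $\gamma_d$ is linear in $y^{\otimes n}$ and has squared norm $\norm{y}^{2n}/n!$. So the parts of $\calG-\calG'$ of degree at most $t$ vanish. Also $\norm{y_i^\pm}^2\le(12\Delta t/m)^2\le t/8$, and $\sum_{n>t}(t/8)^n/n!\le\sum_{n>t}(e/8)^n\le2^{-t}$. Hence the density of $\calG-\calG'$ has norm at most $2\cdot2^{-t/2}$ in $L^2(\gamma_d)$, and so also in $L^1(\gamma_d)$.
\end{proof}

\begin{remark}
If $\Delta\le\sqrt d/34$ and $k\ge(d/\Delta^2)^d$, we may take $m=d$ and $t=\lfloor d^2/(34\Delta)^2\rfloor$. In this range the exponent $d^2/\Delta^2$ in Theorem~\ref{thm:upper} is optimal up to a constant factor.
\end{remark}

\section{Coarse Estimates without Separation}

\begin{theorem}\label{thm:cover}
There are a constant $C_0$ and an algorithm that, for any spherical mixture $\calG$, runs in time $\poly(d,1/w)$ and with probability at least $0.99$ outputs a $C_0\sqrt\ell$-cover of size at most $w^{-C_0}$.
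\end{theorem}

We first treat mixtures whose components are all close to one known Gaussian. We then use that case to carry a cover from one block of coordinates to a larger one.

\subsection{Local Mixtures}

\begin{definition}[Local source]
A \emph{$\beta$-local source} in $\R^n$ produces independent copies of $(\chi,U,V)$, with $\chi\in\{0,1\}$ and a hidden index $J\in[k]$, with the following property. Let $v_j=\Pr[J=j,\chi=1]$, and ignore indices with $v_j=0$. Given $J=j$ and $\chi=1$, the pair $(U,V)$ is distributed as $(Y+G,Y+G')$, where $Y\sim N(m_j,\tau_jI_n)$ is independent of $G,G'$, and
\[
\norm{m_j}^2\le\beta,\qquad n\tau_j^2\le\beta,\qquad 0\le\tau_j\le1/12 .
\]
\end{definition}

Let $p_j$ be the density of $N(m_j,(1+\tau_j)I)$ with respect to $\gamma_n$, and let $p=\sum_jv_jp_j$. Norms of functions are taken with respect to the standard Gaussian measure. Put $M=e^{18\beta}$. By Fact~\ref{fact:integrals}, the densities of $N(m_j,(1+\tau_j)I)$ and $N(\sqrt2m_j,(1+2\tau_j)I)$ have $L^4$ norm at most $M$. The second of these is the law of $(U+V)/\sqrt2$ in component $j$, while $(U-V)/\sqrt2$ is independent of it and standard. So the joint density of $(U,V)$ on the event $\chi=1$ also has $L^4$ norm at most $M$. The same bounds hold on any subset of the coordinates. H\"older's inequality gives
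\begin{equation}\label{eq:holder}
\int|f|^{3/2}q\,d\gamma\le M\qquad\text{whenever }\norm f_2\le1\text{ and }\norm q_4\le M .
\end{equation}
By Fact~\ref{fact:vbe}, an empirical average then estimates $\int fq\,d\gamma$ to error $\xi$, with failure probability $\xi$, from $\poly(M/\xi)$ samples.

\begin{lemma}[Features]\label{lem:features}
Given a $\beta$-local source and $\eps\in(0,1/2)$, one can find in time $\poly(n,e^\beta,1/\eps)$ a vector $F$ of functions, orthonormal in $L^2(\gamma_n)$, that can be evaluated within the same time bound. With probability at least $1-\eps$, the orthogonal projection $\Pi$ onto their span satisfies
\[
v_j\norm{p_j-\Pi p_j}_2^2\le\eps^2\qquad\text{for all }j .
\]
\end{lemma}

\begin{proof}
Let $\eta=\eps^2/(4nM^2)$ and $D=\lceil\log_2(M^2/\eta)\rceil$, and let $h_0,h_1,\dots$ be the orthonormal Hermite polynomials. We build spaces $\calW_r$ of functions of the first $r$ coordinates, starting from the constants $\calW_0$.

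At step $r$, let $\Phi$ be the vector of products $f(x_1,\dots,x_{r-1})h_a(x_r)$, where $f$ runs over the orthonormal basis of $\calW_{r-1}$ and $0\le a\le D$. Its entries are an orthonormal basis of a space $\calW_r^+$. From fresh samples, compute a symmetric estimate $\hat\Gamma$ of
\[
\Gamma=\E[\chi\,\Phi(U)\Phi(V)^T]
\]
with $\norm{\hat\Gamma-\Gamma}\le\eta$, failing with probability at most $\eps/n$. The basis of $\calW_r$ consists of the functions $\iprod{e,\Phi}$, where $e$ runs over orthonormal eigenvectors of $\hat\Gamma$ with eigenvalue above $2\eta$. We output the basis of $\calW_n$.

\emph{Running time.} The entries of $\Gamma$ are inner products of the joint density of $(U,V)$ with orthonormal functions. By Bessel's inequality, $\Gamma$ has Frobenius norm at most $M$, so at most $M^2/\eta^2$ of its eigenvalues exceed $\eta$. Hence $\dim\calW_r\le M^2/\eta^2$. By~\eqref{eq:holder}, polynomially many samples suffice for $\hat\Gamma$. A basis is evaluated by repeating the $r$ steps, each of which is a matrix-vector product.

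\emph{Accuracy.} Fix $j$. Write $p_j=q_1(x_1)\cdots q_n(x_n)$ and $p_j^r=q_1\cdots q_r$. All these functions have norm at least $1$. Let $e_r$ be the squared distance from $p_j^r$ to $\calW_r$, divided by $\norm{p^r_j}_2^2$. Then $e_0=0$.

We have $\iprod{q_r,h_a}=\E[Y_r^a]/\sqrt{a!}$, where $Y_r$ is the $r$th coordinate of $Y$. Replacing $Y_r$ by $\sqrt2Y_r$ shows that $\sum_a2^a\iprod{q_r,h_a}^2\le M^2$. So the part of $q_r$ of degree above $D$ has squared norm at most $\eta$. Consequently the projection of $p_j^r$ onto $\calW_r^+$ keeps at least a fraction $(1-e_{r-1})(1-\eta)$ of its squared norm.

Now let $f\in\calW_r^+$ be a unit vector orthogonal to $\calW_r$. Since $U$ and $V$ are independent and identically distributed given $Y$, Jensen's inequality gives
\[
3\eta\ \ge\ \E[\chi f(U)f(V)]=\sum_iv_i\,\E\big[(\E[f(U)\mid Y])^2\ \big|\ J=i,\chi=1\big]\ \ge\ v_j\iprod{f,p_j^r}^2 .
\]
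So passing from $\calW_r^+$ to $\calW_r$ loses at most $3\eta/v_j$ in squared norm. Altogether $e_r\le e_{r-1}+\eta+3\eta/v_j$. Therefore $v_j\norm{p_j-\Pi p_j}_2^2=v_je_n\norm{p_j}_2^2\le4n\eta M^2=\eps^2$.
\end{proof}

\begin{lemma}[Posterior means]\label{lem:posterior}
Suppose that each draw from a $\beta$-local source also carries a vector $Z\in\R^{n'}$. Given $J=j$ and $\chi=1$, suppose that $Z\sim N(b_j,s_j^2I)$ independently of $(U,V)$, where $s_j\le\Lambda$ and $\norm{b_i-b_j}\le\Lambda$ for all $i,j$. Let $g=\sum_jv_jp_jb_j/p$ and $\alpha\in(0,1/2)$. In time $\poly(n,n',k,e^\beta,1/\alpha)$ one can find a function $\hat g$, evaluable within the same time, such that with probability at least $1-\alpha$,
\[
\int_{\{\norm{\hat g-g}>\alpha\Lambda\}}p\,d\gamma_n\le\alpha .
\]
\end{lemma}

\begin{proof}
Take $F$ from Lemma~\ref{lem:features} with $\eps=\alpha^2/(8\sqrt k)$. Let $\hat\E$ denote the average over one fresh batch of samples, and put
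\[
\hat p(u)=\hat\E[\chi F(U)^T]F(u),\qquad \hat q(u)=\hat\E[\chi ZF(U)^T]F(u),\qquad \hat g=\hat q/\hat p .
\]
Shifting or scaling $Z$ acts in the same way on $g$ and $\hat g$. So in the analysis we may assume that $\Lambda=1$ and all $\norm{b_j}\le1$.

Let $q=\sum_jv_jp_jb_j$. With exact expectations, $\hat p$ and $\hat q$ would be $\Pi p$ and $\Pi q$. These are within $\sum_j\sqrt{v_j}\,\eps\le\sqrt k\eps$ of $p$ and $q$ in $L^2$. By~\eqref{eq:holder}, a batch of polynomial size adds at most $\eps$ to each error, except with probability $\eps$. Then the function $\mathrm{err}=|\hat p-p|+\norm{\hat q-q}$ has integral at most $4\sqrt k\eps=\alpha^2/2$. Hence $p$ has integral at most $\alpha$ over the set where $\mathrm{err}>\alpha p/2$. Off this set, $\hat p\ge p/2$ and
$\norm{\hat g-g}=\norm{(\hat q-q)-g(\hat p-p)}/\hat p\le\alpha$, because $\norm g\le1$.
\end{proof}

\subsection{Doubling the Dimension}

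Let $C_1=10^6$ and $a_0=4C_1+20$. In the rest of this section $L=K'\log(d/w)$, where $K'$ is the constant of the next lemma.

\begin{lemma}[One round]\label{lem:round}
There are constants $C_2\ge1$ and $K'\ge C_2^2$ with the following property. Let $A,B,A'$ be mutually orthogonal subspaces with $\dim A=\dim B=n\ge C_1L$. Suppose that for all $i,j$ the projections of $\mu_i-\mu_j$ onto these three subspaces have lengths within a factor $16$ of each other. Given a $\sqrt L$-cover $\calZ$ on $A$ with $|\calZ|\le(d/w)^{a_0}$, one can generate in time $\poly(d,1/w)$ a random point $\hat z\in A'$ such that
\[
\Pr\big[\norm{\hat z-\mu_j^{A'}}\le C_2\sigma_j\sqrt\ell\,\big]\ge w/4\qquad\text{for every }j .
\]
\end{lemma}

We first deduce the theorem.

\begin{proof}[Proof of Theorem~\ref{thm:cover}]
Let $n_0=\lceil C_1L\rceil$. If $d<4n_0$, then $d=O(\log(d/w))$, and so $d=O(\ell)$. For each $j$, a sample lies within $\sigma_j\sqrt{2d}$ of $\mu_j$ with probability at least $w/2$. Thus $\lceil(2/w)\log(100/w)\rceil$ samples form the required cover.

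Otherwise, choose a uniformly random orthonormal basis and divide it into two halves, spanning $H$ and $H'$. Let $T$ be the largest integer with $2(2^{T+1}-1)n_0\le\lfloor d/2\rfloor$; then $d<16\cdot2^Tn_0$. Inside $H$, choose disjoint blocks of coordinates $A_0,B_0,\dots,A_T,B_T$ with $\dim A_t=\dim B_t=2^tn_0$, and put $A_{T+1}=H'$. The dimensions of $A_t,B_t,A_{t+1}$ are within a factor $16$ of each other. By Fact~\ref{fact:jl} and a union bound, all these triples satisfy the hypothesis of Lemma~\ref{lem:round} except with probability $4dk^2e^{-n_0/4}<10^{-3}$.

To get a cover on $A_0$, average $4C_1$ samples. With probability at least $w^{4C_1}/2$, they all come from component $j$ and their average is within $\sigma_j\sqrt{2n_0/(4C_1)}\le\sigma_j\sqrt L$ of $\mu_j$ on $A_0$. So $\lceil2w^{-4C_1}\log(10^3d/w)\rceil\le(d/w)^{a_0}$ such averages form a $\sqrt L$-cover on $A_0$, except with probability $10^{-3}/d$.

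Given a $\sqrt L$-cover on $A_t$ with $t<T$, run Lemma~\ref{lem:round} independently $\lceil(4/w)\log(10^3d/w)\rceil$ times. Since $C_2\sqrt\ell\le\sqrt L$, the outputs form a $\sqrt L$-cover on $A_{t+1}$, except with probability $10^{-3}/d$. In the last round $t=T$, run it only $\lceil(4/w)\log(10^3/w)\rceil$ times. This gives a $C_2\sqrt\ell$-cover on $H'$ except with probability $10^{-3}$.

Repeat with $H$ and $H'$ exchanged. The sums of a point from each of the two final lists form a $C_2\sqrt{2\ell}$-cover of size $\poly(1/w)$. The total failure probability is below $0.01$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:round}}

The \emph{label} of a sample $x$ is the pair $(z,s)$, where $z$ is the point of $\calZ$ nearest to $x^A$, and $s$ is $\norm{x^A-z}/\sqrt n$ rounded down to an integer power of $1+n^{-1/2}$. Put
\[
\theta=8\sqrt{L/n}\le\frac1{100},\qquad \nu=\frac{w}{40d|\calZ|},\qquad \alpha=\frac{\nu}{200d},\qquad \beta=\frac{190^2L}{K},
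\]
where $K\ge2$ is a constant fixed at the end of the proof.

\medskip
\hrule
\medskip
\noindent\textbf{One Round of Doubling}
\begin{enumerate}\itemsep0pt
\item Draw a test sample and compute its label $(z,s)$. Let $s_0=s/(1+\theta)$. For every later sample, set $\chi=1$ if it has the same label and $\chi=0$ otherwise.
\item Draw $\lceil100n/\nu\rceil$ samples. Let $c$ be the average of $x^B$ over the first $n$ of them with $\chi=1$. Give up if there are fewer than $n$.
\item From any sample $x$, form $Z=x^{A'}$ and
\[
U=\frac{x^B-c+s_0G_0+s_0\sqrt{K-2}\,G_1}{s_0\sqrt K},\qquad
V=\frac{x^B-c-s_0G_0+s_0\sqrt{K-2}\,G_2}{s_0\sqrt K}.
\]
Apply Lemma~\ref{lem:posterior} to fresh draws of $(\chi,U,V,Z)$, with parameters $\beta$ and $\alpha$.
\item Output $\hat z=\hat g(U)$, where $U$ is formed from the test sample.
\end{enumerate}
\hrule
\medskip

\paragraph{Labels are accurate.} Say that $(z,s)$ \emph{fits} component $j$ if
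\[
\norm{z-\mu_j^A}\le5\sigma_j\sqrt L\qquad\text{and}\qquad|s/\sigma_j-1|\le\theta .
\]
We will have $K'\ge a_0$, so $|\calZ|\le e^L$. By Lemma~\ref{lem:nearest} and Fact~\ref{fact:length}, a sample from component $j$ satisfies the first condition and $\big|\norm{x^A-z}-\sigma_j\sqrt n\big|\le7\sigma_j\sqrt L$, except with probability $3e^{-L}$. Its label then fits $j$.

We will check that the procedure uses at most $e^{L/2}$ samples. We may therefore assume that each sample is conditioned on its label fitting its component; this changes the probability of any outcome by at most $3e^{-L/2}\le w/4$. After conditioning, every weight is at least $0.9w$. The conditioning involves only $J$ and $x^A$, so given $J$ and the label, $x^B$ and $x^{A'}$ are still independent with their original Gaussian laws.

Fix $j$ and condition on the test sample coming from $j$. It suffices to show that the procedure succeeds with probability at least $0.8$, because $0.8\cdot0.9w-w/4\ge w/4$.

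For a given label, let $v_i$ be the probability that a sample comes from $i$ and has that label. We claim that with probability at least $1-2/36$, the label of the test sample satisfies
\begin{equation}\label{eq:goodlabel}
v_j\ge\nu\qquad\text{and}\qquad v_j\ge\frac w{40}\sum_iv_i .
\end{equation}
Indeed, at most $d|\calZ|$ labels fit $j$. So for each of the two conditions, the sum of $v_j$ over the labels violating it is at most $w/40$, while component $j$ has weight at least $0.9w$. Fix a label that satisfies~\eqref{eq:goodlabel}.

\paragraph{The source is local.} If the label fits $i$ and $i'$, then $s_0\le\sigma_i\le1.02s$, and $\mu_i,\mu_{i'}$ are within $11s\sqrt L$ of each other on $A$. So they are within $\Lambda=176s\sqrt L$ on both $B$ and $A'$. By Chebyshev's inequality, Step~2 gives up with probability at most $0.01$. The point $c$ is a convex combination of such means $\mu_{i'}^B$, plus noise of expected squared length at most $(1.02s)^2$. With probability at least $0.99$ the noise has length at most $11s$, and then $\norm{\mu_i^B-c}\le190s_0\sqrt L$ for all $i$ that the label fits.

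Given $J=i$ and $\chi=1$, the vectors $U,V$ are jointly Gaussian, each with mean $m_i$ and covariance $(1+\tau_i)I$, and with cross-covariance $\tau_iI$, where
\[
m_i=\frac{\mu_i^B-c}{s_0\sqrt K},\qquad 0\le\tau_i=\frac{\sigma_i^2/s_0^2-1}{K}\le\frac{5\theta}K .
\]
Thus $\norm{m_i}^2\le\beta$ and $n\tau_i^2\le1600L/K^2\le\beta$, and the source is $\beta$-local. Lemma~\ref{lem:posterior} applies with $b_i=\mu_i^{A'}$. The vector $U$ of the test sample has density $p_j\le p/\nu$ and is independent of $\hat g$. So $\norm{\hat g(U)-g(U)}\le\alpha\Lambda\le s$, except with probability $\alpha+\alpha/\nu\le0.01$.

\paragraph{The posterior mean is close.} Let $\pi_i=v_ip_i/p$ and $t_i=\norm{m_i-m_j}$. Since $\norm{b_i-b_j}\le16s_0\sqrt K\,t_i$,
\[
\norm{g(U)-b_j}\le16\sigma_j\sqrt K\sum_i\pi_i(U)\,t_i .
\]
For $i\ne j$ we have $p\ge2\sqrt{v_iv_jp_ip_j}$. With~\eqref{eq:goodlabel} and Fact~\ref{fact:integrals} this gives
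\[
\E\,\pi_i(U)=\int\frac{v_ip_ip_j}{p}\,d\gamma_n\le\frac12\sqrt{\frac{v_i}{v_j}}\int\sqrt{p_ip_j}\,d\gamma_n\le\sqrt{10/w}\;e^{-t_i^2/9}.
\]
If $t_i\ge10\sqrt\ell$, then $t_ie^{-t_i^2/9}\le2e^{-t_i^2/18}\le2w^5$. Hence $\E\sum_i\pi_i(U)t_i\le10\sqrt\ell+2kw^5\sqrt{10/w}\le12\sqrt\ell$. By Markov's inequality, with probability at least $0.9$ we have $\norm{g(U)-b_j}\le1920\sigma_j\sqrt{K\ell}$. The output then has the required accuracy with $C_2=2000\sqrt K$. The failure probabilities add up to $2/36+0.03+0.1<0.2$.

\paragraph{Choosing the constants.} The time and the number of samples are at most $(d/w)^ae^{a\beta}$, where $a\ge a_0$ is a constant that does not depend on $K$ or $K'$. Take $K=4a\cdot190^2$, so that $e^{a\beta}=e^{L/4}$. Then take $K'=\max\{4a,C_2^2\}$. The procedure uses at most $e^{L/2}=\poly(d,1/w)$ time and samples, as we assumed. \qed

\section{Efficient Algorithms with \texorpdfstring{$\Omega(\Delta^*)$}{Omega(Delta*)} Separation}\label{sec:equal}

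All mixtures in this section are standard, with distinct means and unknown weights at least $w$.

\begin{theorem}\label{thm:upper}
Given $\Delta>0$, one can learn any standard $\Delta$-separated mixture to accuracy $\delta$ in time
\[
\poly(d,1/w,1/\delta)\cdot\exp\big(O(\min\{d,\log k\}^2/\Delta^2)\big).
\]
\end{theorem}

\begin{theorem}\label{thm:instance}
\textup{(i)} Given a number $\bar\kappa\ge\kappa$, one can learn any standard mixture to accuracy $\delta$ in time $\poly(d,1/w,1/\delta,\bar\kappa)$.

\textup{(ii)} Fix any means with $\kappa\ge2$. An algorithm that is told these means, and learns all standard mixtures on them with weights at least $w/2$ to accuracy $w/20$, needs $\Omega(\kappa)$ samples.
\end{theorem}

Both follow from one algorithm and two bounds on condition numbers.

\begin{proposition}\label{prop:spectral}
There is a constant $K$ such that, given $\bar\kappa\ge\kappa_K$, one can learn any standard mixture to accuracy $\delta$ in time $\poly(d,1/w,1/\delta,\bar\kappa)$.
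\end{proposition}

\begin{lemma}\label{lem:kappa}
If the means are $\Delta$-separated, then $\kappa\le k^{O(1)}\exp\big(O(\min\{d,\log k\}^2/\Delta^2)\big)$.
\end{lemma}

\begin{lemma}\label{lem:noise}
For every $K\ge1$ there is $\vartheta>0$, depending only on $K$, such that $\kappa_K\le(k\kappa)^{1/\vartheta}$.
\end{lemma}

\begin{proof}[Proof of Theorems~\ref{thm:upper} and~\ref{thm:instance}]
The number $\kappa_K$ is the condition number $\kappa$ of the points $\mu_j/\sqrt K$. So Theorem~\ref{thm:upper} follows from Proposition~\ref{prop:spectral} and Lemma~\ref{lem:kappa}. Part (i) of Theorem~\ref{thm:instance} follows from Proposition~\ref{prop:spectral} and Lemma~\ref{lem:noise}.

For (ii), take $a$ with $\norm a_1=1$ and $\norm{\sum_ja_jN(\mu_j,I)}_1=1/\kappa$. Then $|\sum_ja_j|\le1/\kappa$. Subtracting this sum from $a_1$ gives a vector $a'$ with sum zero, $1/2\le\norm{a'}_1\le2$ and $\norm{\sum_ja'_jN(\mu_j,I)}_1\le2/\kappa$. The weight vectors $(w_j)$ and $(w_j+wa_j'/4)$ have entries at least $w/2$. They differ by at least $w/8$ in $\ell_1$, so no output is accurate to $w/20$ for both. The two mixtures are within $w/(2\kappa)$ in $L^1$, so telling them apart takes $\Omega(\kappa)$ samples.
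\end{proof}

\subsection{The Spectral Algorithm: Proof of Proposition~\ref{prop:spectral}}

Assume $\delta\le1/4$. Let $Q=d\bar\kappa/(w\delta)$, $L=K''\log Q$ and $\beta=125L/K$, where $K\ge5$ and $K''$ are constants chosen at the end. In this proof, ``polynomial'' means at most $(QLe^\beta)^a$ for a constant $a$ that does not depend on $K$ or $K''$.

Compute a cover $\calZ$ by Theorem~\ref{thm:cover}. Split each later sample into five views $X_1,\dots,X_5$ of variance $5$. For large $K''$, Lemma~\ref{lem:nearest} shows that the nearest points $z(X_1),z(X_2)\in\calZ$ are both within $R=5\sqrt{5L}$ of $\mu_J$, except with probability $2e^{-L}$. We will use at most $e^{L/2}$ samples, so as before we may condition every sample on this event. Given $J$, the views stay independent, $X_1$ and $X_2$ have the same law, and the other three stay Gaussian. The weights become $\tilde w_j=w_j(1\pm4e^{-L})\ge w/2$. Let $h_{jz}=\Pr[z(X_1)=z\mid J=j]$.

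\paragraph{Features.} For $z\in\calZ$, let $\chi$ indicate that $z(X_1)=z$, and put
\[
U_z=(X_3-z+\sqrt{K-5}\,G)/\sqrt K,\qquad V_z=(X_4-z+\sqrt{K-5}\,G')/\sqrt K .
\]
This is a $\beta$-local source with $\tau_j=0$ and $v_j=\tilde w_jh_{jz}$. Let $p_{jz}$ be its component densities. Apply Lemma~\ref{lem:features} with $\eps=\sqrt w/(100|\calZ|\bar\kappa)$ to get $F_z$ and $\Pi_z$. All these calls succeed with probability at least $0.99$.

For a new sample, let $\Psi$ be the vector with one block for each $z\in\calZ$, equal to $F_z(U_z)$ for $z=z(X_1)$ and to zero otherwise. Define $\Psi'$ in the same way from $z(X_2)$ and $V_z$. Given $J$, the vectors $\Psi$ and $\Psi'$ are independent and identically distributed. Let $A$ be the matrix whose $j$th column is $\E[\Psi\mid J=j]$.

We claim that $A$ is well conditioned. For $a\in\R^k$, block $z$ of $Aa$ lists the coefficients of $\Pi_z\sum_ja_jh_{jz}p_{jz}$. Lemma~\ref{lem:features} gives $h_{jz}\norm{p_{jz}-\Pi_zp_{jz}}_2\le\eps\sqrt{2/w}$. The $L^2$ norm dominates the $L^1$ norm, and the $L^1$ norm of a measure is unchanged by an affine change of variables. Therefore
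\[
\sum_z\norm{(Aa)_z}\ \ge\ \sum_z\Bignorm{\sum_ja_jh_{jz}N(\mu_j,KI)}_1-|\calZ|\,\eps\sqrt{2/w}\,\norm a_1\ \ge\ \frac{\norm a_1}{2\bar\kappa},
\]
where the last step uses the triangle inequality and $\sum_zh_{jz}=1$. So the least singular value of $A$ is at least $1/(2\bar\kappa\sqrt{|\calZ|})$.

\paragraph{Centering.} Join two points of $\calZ$ if they are within $2R$. Number the connected parts of this graph $1,2,\dots$, and choose a root in each. All points within $R$ of $\mu_j$ lie in one part, with number $\iota_j$ and root $c_j$. So $\iota_J$ and $c_J$ can be read off from $z(X_1)$. Let $Z=(X_5-c_J,\iota_J)\in\R^{d+1}$. Given $J=j$, it is independent of $\Psi,\Psi'$ and has mean $b_j=(\mu_j-c_j,\iota_j)$, where $\norm{b_j}\le3R|\calZ|$. Moreover $\norm{b_i-b_j}\ge1/\bar\kappa$ for $i\ne j$. This is clear if $\iota_i\neq\iota_j$, and otherwise it follows from $2/\bar\kappa\le\norm{N(\mu_i,KI)-N(\mu_j,KI)}_1\le\norm{\mu_i-\mu_j}$.

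\paragraph{Moments.} With $W=\diag(\tilde w_j)$, conditional independence gives, for $1\le r\le d+1$,
\[
t=\E\Psi=AW\mathbf 1,\qquad T_0=\E[\Psi\Psi'^T]=AWA^T,\qquad T_r=\E[Z(r)\Psi\Psi'^T]=AW\diag(b_j(r))A^T .
\]
By~\eqref{eq:holder}, the entries being averaged have polynomial moments of order $3/2$. So for any inverse polynomial $\xi$, polynomially many samples give an estimate $\hat t$ and symmetric estimates $\hat T_r$, all with error at most $\xi$, with probability at least $0.99$.

\paragraph{Recovery.} The matrix $T_0$ has rank $k$, and its nonzero eigenvalues are at least $\lambda=w/(8\bar\kappa^2|\calZ|)$. Let $\xi\le\lambda/4$. Scale the top $k$ eigenvectors of $\hat T_0$ to form a matrix $H$ with $H^T\hat T_0H=I_k$ and $\norm H^2\le2/\lambda$. The square matrix $E=H^TAW^{1/2}$ satisfies $\norm{EE^T-I}\le2\xi/\lambda$. By the polar decomposition, it is within $2\xi/\lambda$ of an orthogonal matrix with columns $o_1,\dots,o_k$. Up to errors of $\xi$ times a polynomial, we therefore have
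\[
D_r:=H^T\hat T_rH\approx\sum_jb_j(r)\,o_jo_j^T\quad(r\geq 1),\qquad H^T\hat t\approx\sum_j\sqrt{\tilde w_j}\,o_j .
\]
Draw $u\sim\gamma_{d+1}$. With probability at least $0.98$, we have $\norm u\le10\sqrt{d+1}$ and the numbers $\iprod{u,b_j}$ are at least $1/(100k^2\bar\kappa)$ apart. By Fact~\ref{fact:dk}, the unit eigenvectors $\hat o_j$ of $\sum_ru(r)D_r$ then agree with the $o_j$ up to order, sign, and an error of $\xi$ times a polynomial. With an error of the same form,
\[
\hat o_j^TD_r\hat o_j\approx b_j(r),\qquad\iprod{\hat o_j,H^T\hat t}^2\approx\tilde w_j .
\]
Choose $\xi$ so that these errors are below $\delta w/(2d)$. Rounding the last coordinate of $b_j$ identifies $\iota_j$ and hence $c_j$. This yields $\mu_j$ and $w_j$ to accuracy $\delta$.

\paragraph{Choosing the constants.} After computing the cover, we used at most $(QLe^\beta)^a$ time and samples. Take $K=500a$, so that $e^{a\beta}=e^{L/4}$. Then take $K''$ so large that $(QL)^a\le e^{L/4}$ and $2e^{-L/2}\le0.01\delta$. The total is at most $e^{L/2}=\poly(Q)$, and the failure probabilities add up to less than $0.1$. \qed

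\subsection{Isolating One Mean: Proof of Lemma~\ref{lem:kappa}}

Let $\norm a_1=1$. Reorder and translate so that $|a_1|=\max_j|a_j|\ge1/k$ and $\mu_1=0$, and put $r_j=\norm{\mu_j}$. We construct a statistic of one sample whose expectation $\E_j$ under $N(\mu_j,I)$ is large for $j=1$ and small otherwise. Split the sample into three views $X_1,X_2,X_3$ of variance $3$.

\paragraph{A radial function.} Let $m=\min\{d,\lceil\log k\rceil\}$, $R=20m/\Delta$, and
\[
\phi(r)=\Big(\frac{\sin(10r/\Delta)}{10r/\Delta}\Big)^{2m}=\sum_{n\ge0}\phi_nr^{2n}.
\]
This is the characteristic function of a distribution on $[-R,R]$, so $|\phi_n|\le R^{2n}/(2n)!$. We claim that
\begin{equation}\label{eq:isolate}
\sum_{j>1}\phi(r_j)\le1/10 .
\end{equation}
If $m=\lceil\log k\rceil$, the sum is at most $k\cdot100^{-m}\le1/10$. If $m=d$, comparing volumes shows that at most $(5\cdot2^s)^d$ means have $2^s\Delta\le r_j<2^{s+1}\Delta$. The sum is then at most $\sum_{s\ge0}(5\cdot2^s)^d(10\cdot2^s)^{-2d}\le1/10$.

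\paragraph{Estimating it on $k$ points.} Define symmetric tensors $H_n(x)$ by
\[
\sum_{n\ge0}\iprod{H_n(x),u^{\otimes n}}/n!=e^{\iprod{u,x}-3\norm u^2/2}.
\]
For $X\sim N(\mu,3I)$, the right side has expectation $e^{\iprod{u,\mu}}$, so $\E H_n(X)=\mu^{\otimes n}$. The product of the right sides for $u$ and $u'$ has expectation $e^{\iprod{u+u',\mu}+3\iprod{u,u'}}$. Comparing coefficients and extending bilinearly gives, for each symmetric tensor $e$ of order $n$ and unit Euclidean norm,
\[
\E\iprod{e,H_n(X)}^2=\sum_{i=0}^n\binom ni^2i!\,3^i\,\norm{e(\mu^{\otimes(n-i)},\cdot)}^2\le\sum_{i=0}^n\binom ni(3n)^i\norm\mu^{2(n-i)}=(\norm\mu^2+3n)^n .
\]
Here $e(\mu^{\otimes(n-i)},\cdot)$ is the contraction of $e$ with $n-i$ copies of $\mu$.

Let $e$ run over an orthonormal basis of the span of $\mu_1^{\otimes n},\dots,\mu_k^{\otimes n}$, which has at most $k$ elements. Put $\psi_n=\sum_e\iprod{e,H_n(X_2)}\iprod{e,H_n(X_3)}$. Then $\E_j\psi_n=\sum_e\iprod{e,\mu_j^{\otimes n}}^2=r_j^{2n}$ and $(\E_j\psi_n^2)^{1/2}\le k(r_j^2+3n)^n$. Using $n^n/(2n)!\le1/n!$, the sum $\psi=\sum_n\phi_n\psi_n$ satisfies
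\[
\E_j\psi=\phi(r_j),\qquad(\E_j\psi^2)^{1/2}\le k\sum_n\frac{(2R^2)^n\big(r_j^{2n}+(3n)^n\big)}{(2n)!}\le k\big(e^{2Rr_j}+e^{6R^2}\big).
\]

\paragraph{Suppressing distant means.} Let $t=\sqrt{6\log(2k)}$, and let $\chi$ indicate that $\iprod{X_1,\mu_j}\le tr_j$ for all $j>1$. The Gaussian tail bound gives $\E_1\chi\ge1/2$ and $\E_j\chi\le e^{-(r_j-t)_+^2/6}$. Put $\Theta=\chi\psi$. The two factors are independent, so by~\eqref{eq:isolate},
\[
\Big|\sum_ja_j\E_j\Theta\Big|\ge|a_1|\Big(\frac12-\frac1{10}\Big)\ge\frac{2}{5k}.
\]
Since $4Rr-(r-t)_+^2/6\le4Rt+24R^2\le26R^2+2t^2$, we also have $\E_j\Theta^2\le B:=4k^2e^{26R^2+2t^2}$ for all $j$. Truncating $\Theta$ to $[-5kB,5kB]$ changes each expectation by at most $1/(5k)$. The truncated statistic is a bounded randomized function of one sample, so
\[
\frac1{5k}\le5kB\,\Bignorm{\sum_ja_jN(\mu_j,I)}_1 .
\]
Thus $\kappa\le25k^2B=k^{O(1)}e^{O(m^2/\Delta^2)}$. \qed

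\subsection{Comparing Noise Levels: Proof of Lemma~\ref{lem:noise}}

Let $\norm a_1=1$ and $\eps=\norm{\sum_ja_jN(\mu_j,KI)}_1\le1$. Take a measurable $f:\R^d\to[-1,1]$ with $\sum_ja_j\E f(\mu_j+G)\ge1/\kappa$. The function $g(y)=\E f(y+G)$ extends to an entire function on $\mathbb C^d$ with $|g(y+\mathrm iy')|\le e^{\norm{y'}^2/2}$. Let $h_{ij}$ be the probability that $\mu_i$ is the mean nearest to a draw from $N(\mu_j,2KI)$. Then $\sum_ih_{ij}=1$ and $h_{ij}\le e^{-\norm{\mu_i-\mu_j}^2/(16K)}$. Define the entire function
\[
\Phi(\zeta)=\sum_{i,j}a_jh_{ij}\,g\big(\mu_i+\zeta(\mu_j-\mu_i)\big).
\]
We have $\Phi(1)\ge1/\kappa$. On the strip $|\mathrm{Im}\,\zeta|\le1/\sqrt{8K}$, the term $(i,j)$ has modulus at most $|a_j|$, so $|\Phi|\le k$.

Now let $\zeta$ be real with $|\zeta|\le1/\sqrt{2K}$. Split a draw from $N(\mu_j,KI)$ into two views $X_1,X_2$, let $\mu_i$ be the mean nearest to $X_1$, and compute
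\[
f\big(\mu_i+\zeta(X_2-\mu_i)+\sqrt{1-2K\zeta^2}\,G\big).
\]
This statistic lies in $[-1,1]$ and has expectation $\sum_ih_{ij}g(\mu_i+\zeta(\mu_j-\mu_i))$. Hence $|\Phi(\zeta)|\le\eps$ on this segment. The strip and the segment depend only on $K$. By Fact~\ref{fact:two}, $1/\kappa\le\Phi(1)\le k\eps^\vartheta$, where $\vartheta>0$ depends only on $K$. \qed

\section{Efficient Algorithms for Unequal Variances}\label{sec:unequal}

\begin{theorem}\label{thm:unequal}
There is a constant $C$ with the following property. Let $\calG$ be a spherical mixture with unknown variances and unknown weights at least $w$, such that
\[
\norm{\mu_i-\mu_j}\ge C\sqrt{\log(1/w)}\,(\sigma_i+\sigma_j)\qquad\text{for all }i\ne j .
\]
Then $\calG$ can be learned to accuracy $\delta$ in time $\poly(d,1/w,1/\delta)$.
\end{theorem}

Let $N=\lceil w^{-C_3}\rceil$ for a large constant $C_3$, and put $L=2\log N$ and $R_j=5\sigma_j\sqrt L$. Choose $C$ so that
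\begin{equation}\label{eq:sep}
\norm{\mu_i-\mu_j}\ge10(R_i+R_j)\qquad\text{for all }i\neq j.
\end{equation}
We first reduce the cover to exactly $k$ points, and then improve the accuracy.

\begin{lemma}[Pruning]\label{lem:prune}
Under~\eqref{eq:sep}, one can find in time $\poly(d,1/w)$, with probability at least $0.98$, points $z_1,\dots,z_k$ that after reordering satisfy $\norm{z_j-\mu_j}\le R_j$.
\end{lemma}

\begin{lemma}[Refinement]\label{lem:refine}
There is a constant $C_4$ with the following property. Let $\calG$ be a spherical mixture in dimension $n\le k+1$. Suppose we are given a partition $S_1,\dots,S_k$ of $\R^n$, with a polynomial-time membership test, such that $N(\mu_j,\sigma_j^2I)(S_j^c)\le w^{C_4}$ for all $j$. Then we can estimate the parameters of each component $j$ to accuracy $\delta$, with failure probability at most $\delta$, in time $\poly(1/w,1/\delta)$.
\end{lemma}

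\begin{proof}[Proof of Theorem~\ref{thm:unequal}]
Let $S_j$ be the Voronoi cells of the points $z_j$ from Lemma~\ref{lem:prune}. Apply Lemma~\ref{lem:nearest} with $25L$ in place of $L$. Except with probability $e^{-25L}\le w^{C_4}$, the point nearest to a sample from component $j$ is within $5R_j$ of $\mu_j$. By~\eqref{eq:sep}, that point is $z_j$.

The cell containing $x$ depends only on the projection of $x$ onto $E=\mathrm{span}(z_1,\dots,z_k)$. Apply Lemma~\ref{lem:refine}, with accuracy $\delta/(100d)$, to the projection of $\calG$ onto $E$. Do the same for $E\oplus\R u$, for each vector $u$ of an orthonormal basis of $E^\perp$. All runs index the components by the same cells, and together they give every coordinate of every mean.
\end{proof}

\subsection{Pruning the Cover: Proof of Lemma~\ref{lem:prune}}

Take the cover $\calZ$ of Theorem~\ref{thm:cover}. For large $C_3$ it is a $\sqrt L$-cover with $|\calZ|^2\le e^L$. Define a seminorm, bounded by the Euclidean norm, by
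\[
|x|_\calZ=\max_{z\ne z'\in\calZ}\ |\iprod{x,z-z'}|/\norm{z-z'} .
\]
It equals the Euclidean norm on differences of points of $\calZ$. Hence $|\mu_i-\mu_j|_\calZ\ge\norm{\mu_i-\mu_j}-2(R_i+R_j)\ge8(R_i+R_j)$. Let $B(x,r)$ denote its closed balls.

Draw $N$ samples. For large $C_3$, the following hold with probability at least $0.99$, by the Gaussian tail bound, Lemma~\ref{lem:nearest}, the Chernoff bound and Fact~\ref{fact:dkw}.
\begin{itemize}\itemsep0pt
\item Each sample $x$ from component $j$ has $|x-\mu_j|_\calZ\le R_j$ and $\norm{z(x)-\mu_j}\le R_j$.
\item Each component has at least $wN/2$ samples.
\item For each sample $x$ from component $j$ and all $r$, the fraction of that component's samples in $B(x,r)$ is within $\eps=O(\sqrt{L/(wN)})$ of $F_x(r)=N(\mu_j,\sigma_j^2I)(B(x,r))$.
\end{itemize}
We take $C_3$ so large that $320\eps\sqrt L/w^2\le0.1$.

For each sample $x$, let $r(x)$ be the least $r$ such that $B(x,r)$ contains at least $wN/2$ samples and $B(x,2r)$ contains no others. Suppose $x$ comes from component $j$. The samples of $j$ are within $2R_j$ of $x$ in the seminorm, and all other samples are at distance at least $7R_j$. So $r=r(x)\le2R_j$, and $B(x,r)$ contains only samples of $j$.

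We claim that it contains more than half of them. We have $F_x(r)\ge w/2-\eps\ge w/4$ and $F_x(2r)\le F_x(r)+2\eps$, so $\log F_x(2r)-\log F_x(r)\le8\eps/w$. The ball lies in a slab of width $2r$, so $F_x(r)\le r/\sigma_j$, and hence $2R_j/r\le40\sqrt L/w$. The balls are convex and Gaussian measure is log-concave, so $\log F_x$ is concave and nondecreasing. Therefore
\[
\log F_x(2R_j)-\log F_x(r)\le\frac{2R_j}r\cdot\frac{8\eps}w\le0.1 .
\]
As $F_x(2R_j)\ge1-\eps$, the ball contains a fraction at least $e^{-0.1}(1-\eps)-\eps>1/2$ of the samples of $j$.

It follows that two samples $x,x'$ come from the same component exactly when $B(x,r(x))$ and $B(x',r(x'))$ have a sample in common. We output $z(x)$ for one sample $x$ of each class. \qed

\subsection{Improving the Accuracy: Proof of Lemma~\ref{lem:refine}}

Write $P_j=w_jN(\mu_j,\sigma_j^2I)$, and let $\hat P_j$ be the corresponding measure for the current estimates. Measure the error by
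\[
\xi=\sum_i\norm{(\hat P_i-P_i)|_{S_i^c}}_1 .
\]
We start with $\hat P_j=0$, so that $\xi\le w^{C_4}$. Suppose that $\xi\le\eta\le w^{C_4}$. We describe an update after which $\xi\le\eta/2$.

Consider the signed measure
\[
Q_j=\calG|_{S_j}+\hat P_j|_{S_j^c}-\sum_{i\ne j}\hat P_i|_{S_j}
=P_j+(\hat P_j-P_j)|_{S_j^c}-\sum_{i\ne j}(\hat P_i-P_i)|_{S_j}.
\]
The second expression shows that $\norm{Q_j-P_j}_1\le\eta$. The first shows that we can estimate $Q_j$ using samples from $\calG$ and simulated samples from the $\hat P_i$. By Fact~\ref{fact:dkw}, $\poly(1/w,1/\eta,1/\delta)$ samples give, with failure probability at most $\delta\eta/2$, estimates of all the functions $t\mapsto Q_j\{x:x(r)\le t\}$ with uniform error $\eta$. Each estimate is then uniformly within $2\eta$ of $w_j\Phi((t-\mu_j(r))/\sigma_j)$, where $\Phi$ is now the standard normal distribution function.

Let the new $\hat w_j$ be the estimated total mass of $Q_j$. Let $\hat\mu_j(r)$ be the first $t$ at which the estimate for coordinate $r$ reaches $\hat w_j/2$. Let $\hat\mu_j(1)+\hat\sigma_j$ be the first $t$ at which the estimate for coordinate $1$ reaches $\Phi(1)\hat w_j$. Since $\Phi'$ is bounded below on $[-2,2]$,
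\begin{equation}\label{eq:newerr}
\frac{|\hat w_j-w_j|}{w_j},\qquad\frac{|\hat\mu_j(r)-\mu_j(r)|}{\sigma_j},\qquad\frac{|\hat\sigma_j-\sigma_j|}{\sigma_j}\qquad\text{are all }O(\eta/w).
\end{equation}
By~\eqref{eq:newerr} and the first formula of Fact~\ref{fact:integrals}, the density of $\hat P_i-P_i$ with respect to $N(\mu_i,\sigma_i^2I)$ has $L^2$ norm $O(\sqrt n\,\eta/w)$. By the Cauchy--Schwarz inequality, the new error is
\[
\xi\le k\cdot O(\sqrt n\,\eta/w)\cdot w^{C_4/2}\le\eta/2
\]
for large $C_4$, because $k,n\le2/w$. We start from $\eta=w^{C_4}$ and halve $\eta$ after each update, until~\eqref{eq:newerr} gives accuracy $\delta$. This takes $O(\log(1/(w\delta)))$ updates, and the failure probabilities sum to at most $\delta$. \qed

\appendix
\section{Standard Facts}\label{app}

\begin{fact}[\cite{LM00}]\label{fact:length}
For $G\sim\gamma_n$ and $L>0$, $\Pr\big[\,|\norm G-\sqrt n|>2\sqrt L\,\big]\le2e^{-L}$.
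\end{fact}

\begin{fact}[\cite{DG03}]\label{fact:jl}
Let $x\in\R^d$, and let $A$ be a uniformly random subspace of dimension $n$. With probability at least $1-2e^{-n/4}$, $\norm{x^A}$ is within a factor $2$ of $\sqrt{n/d}\,\norm x$.
\end{fact}

\begin{fact}[Gaussian integrals]\label{fact:integrals}
Let $p$ and $p'$ be the densities of $N(m,(1+\tau)I_n)$ and $N(m',(1+\tau')I_n)$ with respect to $\gamma_n$, where $|\tau|,|\tau'|\le1/6$. Completing the square gives
\begin{align*}
\int p^2\,d\gamma_n&=(1-\tau^2)^{-n/2}\,e^{\norm m^2/(1-\tau)},\\
\int p^4\,d\gamma_n&=(1+\tau)^{-3n/2}(1-3\tau)^{-n/2}\,e^{6\norm m^2/(1-3\tau)},\\
\int\sqrt{pp'}\,d\gamma_n&\le e^{-\norm{m-m'}^2/(8+4\tau+4\tau')}.
\end{align*}
In particular, $\norm p_4\le e^{3(\norm m^2+n\tau^2)}$ when $0\le\tau\le1/6$.
\end{fact}

\begin{fact}[\cite{vBE65}]\label{fact:vbe}
If $\E|Z|^{3/2}\le B$, then the average of $N$ independent copies of $Z$ differs from $\E Z$ by more than $\xi$ with probability at most $6B/(\xi^{3/2}\sqrt N)$.
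\end{fact}

\begin{fact}[\cite{Mas90}]\label{fact:dkw}
The empirical distribution function of $N$ independent copies of a real random variable is uniformly within $\eps$ of the true one, except with probability $2e^{-2N\eps^2}$.
\end{fact}

\begin{fact}[\cite{DK70}]\label{fact:dk}
Let $D,D'$ be symmetric matrices, where the eigenvalues of $D$ are simple and at least $g$ apart. Then their unit eigenvectors, ordered by eigenvalue, agree up to sign within $O(\norm{D-D'}/g)$.
\end{fact}

\begin{fact}[Two-constants theorem; see~\cite{Ran95}]\label{fact:two}
Let $S$ be a closed horizontal strip in $\mathbb C$, let $I$ be a segment of positive length in its interior, and let $\zeta\notin I$ be an interior point of $S$. There is $\vartheta\in(0,1)$ such that every entire function with $|\Phi|\le M$ on $S$ and $|\Phi|\le\eps\le M$ on $I$ satisfies $|\Phi(\zeta)|\le\eps^\vartheta M^{1-\vartheta}$.
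\end{fact}

\end{document}
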